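# Local classification of algebraic actions with weak or no hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the small smooth perturbations of a large class of translation actions on compact quotients of semisimple Lie groups, without assuming that the action is stable among algebraic actions. If all nearby algebraic actions satisfy a higher rank condition, then every perturbation is $C^\infty$ conjugate to an algebraic action, possibly of a different dynamical type. This applies to every abelian subgroup of $SL(n,\mathbb R)$ of dimension at least $n$. For partially hyperbolic $\mathbb R^k$ actions we obtain a necessary and sufficient condition for local rigidity.

## 1. Introduction

### 1.1. Algebraic actions

Let $G$ be a connected semisimple Lie group with finite center and no compact factors. Let $\Gamma$ be an irreducible cocompact lattice, and put $X=G/\Gamma$. An *action* of a finite-dimensional real Lie algebra $\mathfrak h$ is a homomorphism $E:\mathfrak h\to\mathrm{Vect}^\infty(X)$. This is the same as a smooth action of the corresponding simply connected group.

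We identify $\mathfrak g=\mathrm{Lie}(G)$ with the vector fields generating left translations, and call $E$ *algebraic* if its image lies in $\mathfrak g$. The algebraic actions form a real affine variety $\mathcal R=\mathrm{Hom}(\mathfrak h,\mathfrak g)$.

Each $v\in\mathfrak g$ is a sum $v_e+v_h+v_n$ of commuting elliptic, hyperbolic and nilpotent elements. On an abelian subalgebra $\mathfrak b$ these components are linear in $v$, and they all commute.

- $\mathfrak b$ is *partially hyperbolic* if some $v_h\neq0$, and *weakly* so if the $v_h$ span a line.
- $\mathfrak b$ is *parabolic* if all $v_h$ vanish and some $v_n\ne0$.
- The *split rank* of $\mathfrak b$ is the codimension in $\mathfrak b$ of its subspace of elliptic elements.

We apply the same words to an algebraic $\mathbb R^k$ action with image $\mathfrak b$. The centralizer of $v$ in $\mathfrak g$ is denoted by $Z(v)$.

### 1.2. Rigidity and related notions

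An action $\rho_0\in\mathcal R$ is *locally algebraic* if, for some $\ell$, every action sufficiently $C^\ell$ close to $\rho_0$ is $C^\infty$ conjugate to an algebraic action. It is *strongly locally rigid* if that algebraic action can be taken to be $\rho_0$ composed with an automorphism of $\mathfrak h$.

An *$\varepsilon$-period* of $E$ is a vector $v\in\mathfrak h$ with $|v|\ge1$ such that the time-one map of $E(v)$ moves every point by less than $\varepsilon$. We say that $\rho\in\mathcal R$ has an *elliptic direction* if $\rho(v)$ is elliptic, possibly zero, for some $v\ne0$.

### 1.3. History and motivation

Katok and Spatzier proved local rigidity of higher rank algebraic Anosov actions [KS2]. For partially hyperbolic actions, Damjanović and Katok introduced a KAM method [DK1], and the geometric method was carried to great generality by Vinhage and Wang [VW]. Z. J. Wang [W2] showed that abelian actions on $G/\Gamma$ with two independent Lyapunov functionals are locally algebraic.

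Less is known when hyperbolicity is weak or absent. Mieczkowski [M] and Ramírez [R] proved cocycle rigidity for unipotent actions containing generators from two commuting copies of $\mathfrak{sl}_2$. Damjanović and Katok [DK2] treated the unipotent $\mathbb R^2$ action for $G=SL(2,\mathbb R)^2$. Their theorem is transversal: a suitable *family* of perturbations contains one member conjugate to the original action.

The closest work to ours is [W1], where Wang proved strong local rigidity of parabolic and weakly partially hyperbolic actions for the first time. There $G$ has a factor $SL(n,\mathbb R)$, the action contains root elements in a special position, and it is *geometrically stable*. Stability forces every nearby algebraic action to be conjugate to a linear time change of the given one. Three questions remain.

$(Q_1)$ Can perturbations be classified when stability fails? Abelian subalgebras have continuous moduli, and a parabolic action can be a limit of Weyl chamber flows.

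$(Q_2)$ Exactly which partially hyperbolic $\mathbb R^k$ actions are locally algebraic?

$(Q_3)$ Is the action of an abelian subgroup of maximal dimension in $SL(n,\mathbb R)$ strongly locally rigid for all $n\ge4$? This is asked in [W1] and answered there for $n\ge6$.

### 1.4. Results of the paper

**Definition 1.1.** An abelian subalgebra $\mathfrak b\subset\mathfrak g$ has *higher rank* if one of the following holds.

- **(H)** $\mathfrak b$ is partially hyperbolic and has split rank at least two.
- **(P)** $\mathfrak b$ is parabolic, the centralizers of the nonzero $v_n$ ($v\in\mathfrak b$) generate $\mathfrak g$, and $y_n\notin[x_n,\mathfrak g]$ for some $x,y\in\mathfrak b$ with $x_n\neq0$.

An action $\rho\in\mathcal R$ has higher rank if $\rho(\mathfrak a)$ does for some abelian subalgebra $\mathfrak a\subset\mathfrak h$.

**Theorem 1.2.** *Let $\rho_0\in\mathcal R$.*

1. *If every algebraic action near $\rho_0$ has higher rank, then $\rho_0$ is locally algebraic.*
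2. *Suppose every algebraic action near $\rho_0$ has higher rank or an elliptic direction. Then there is $\ell$ such that, for each $\varepsilon>0$, every action sufficiently $C^\ell$ close to $\rho_0$ is $C^\infty$ conjugate to an algebraic action or has an $\varepsilon$-period.*

*As the perturbation tends to $\rho_0$, the conjugacy tends to the identity in $C^1$ and the algebraic action tends to $\rho_0$.*

The algebra $\mathfrak h$ is arbitrary, and $\mathcal R$ may be singular at $\rho_0$. Two nonzero nilpotent elements lying in commuting copies of $\mathfrak{sl}_2$ span a plane satisfying (P). So the two main theorems of [W1] are special cases, and they hold for every $G$.

The next theorem answers $(Q_1)$ for all sufficiently large abelian subgroups.

**Theorem 1.3.** *Let $G$ be simple, and let $2m(G)$ be the least dimension of a nonzero adjoint orbit. Suppose $\rho_0$ is injective on an abelian subalgebra of $\mathfrak h$ of dimension greater than $m(G)$. Then $\rho_0$ is locally algebraic.*

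The answer to $(Q_2)$ is as follows.

**Theorem 1.4.** *A partially hyperbolic algebraic $\mathbb R^k$ action is locally algebraic if and only if it is not a limit of algebraic $\mathbb R^k$ actions of split rank one.*

Sufficiency is due to [W2] when there are two independent Lyapunov functionals. The weakly partially hyperbolic case is the new one.

Theorem 1.4 also shows that the bound in Theorem 1.3 is sharp for $Sp(2n,\mathbb R)$ and $SU(p,q)$. In these groups $m(G)$ equals the absolute rank, and there is a Cartan subalgebra of split rank one.

**Corollary 1.5.** *Let $G=SL(n,\mathbb R)$, $n\ge4$. The action of every abelian subalgebra of dimension at least $n$ is locally algebraic. If the dimension is maximal, the action is strongly locally rigid.*

This settles $(Q_3)$.

**Corollary 1.6.** *Let $G=SL(n,\mathbb R)$ with $n=5$ or $n\ge7$. The action of the centralizer of any regular element of $\mathfrak g$ is locally algebraic.*

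For a single nilpotent Jordan block this action is unipotent, and it is a limit of Weyl chamber flows.

**Corollary 1.7.** *Suppose $G$ has at least two simple factors, and let $\mathfrak a\subset\mathfrak g$ be abelian and equal to its own centralizer. Then the alternative of Theorem 1.2(2) holds for the action of $\mathfrak a$. If two of the factors have no compact Cartan subgroup, the action is locally algebraic.*

Thus all small perturbations of the unipotent $\mathbb C^k$ action for $G=SL(2,\mathbb C)^k$, $k\ge2$, are algebraic. Each individual small perturbation of the action in [DK2] is algebraic or has an $\varepsilon$-period.

**Remark 1.8.** For parabolic actions we prove only a sufficient condition. For example, we do not decide the case $n=6$ of Corollary 1.6.

## 2. Proof strategy

### 2.1. Solving the linearized equation

Averaging along one-parameter subgroups gives an $L^2$ approximate solution. Up to a weakly small error, it is smooth along centralizers. This step adapts the higher rank and centralizer arguments of [KS1, R, W1, W2], and uses only decay of matrix coefficients.

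The centralizers may generate $\mathfrak g$ without spanning it. Regularity along them then gives ordinary Sobolev estimates with a multiplicative loss. A loss factor of two or more is beyond the usual Nash–Moser scheme [LZ]. We therefore measure frequency with a sub-Riemannian norm, and solve the equation *without increasing that frequency*. The smoothing in Section 7 plays the role of the directional smoothing operators of [W1].

### 2.2. Convergence in the iteration

Since frequency is preserved, we can repeat the linear step as often as we like before passing to ordinary norms. The multiplicative loss is paid once, while the nonconstant part of the perturbation becomes small to arbitrarily high order. The Łojasiewicz inequality then places the constant part near $\mathcal R$.

Our constants blow up where the Jordan type of the action changes. However, they are semialgebraic. At each step we choose a scale and an algebraic base point that is much closer to the current action than to the locus of blow-up. This choice replaces geometric stability.

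## 3. Notations and preparatory steps

### 3.1. Notation throughout this paper

1. Put $d=\dim\mathfrak g$. Fix a maximal compact subgroup $\mathcal K$, with Lie algebra $\mathfrak k$. Fix Euclidean norms on $\mathfrak h$ and $\mathfrak g$, the latter $\mathcal K$-invariant with $|[v,w]|\le|v||w|$.
2. Put $\pi(g)f(p)=f(g^{-1}p)$ and $vf=d\pi(v)f$. We write $\|\cdot\|$ for the $L^2$ norm, $\|\cdot\|_j$ for the Sobolev norm of order $j\in\mathbb Z$, and $L^2_0$ for the functions of mean zero.
3. Let $\chi(v)$ be the largest real part of an eigenvalue of $\mathrm{ad}\,v$. It depends only on $v_h$, and is a norm on the hyperbolic parts of an abelian subalgebra. Also $\|\mathrm{Ad}\exp tv\|\ge e^{|t|\chi(v)}$.
4. For non-elliptic $v$, put $\mathfrak s(v)=Z(v_h)$ if $v_h\ne0$, and $\mathfrak s(v)=Z(v_n)$ otherwise.
5. Fix a representative $u$ of each of the finitely many nonzero nilpotent orbits. Let $Q_u$ be the identity component of its centralizer in $G$, and $\mathcal K_u$ a maximal compact subgroup of $Q_u$. The group $Q_u$ is a semidirect product of a reductive group and a unipotent group with Lie algebra $Z(u)\cap[u,\mathfrak g]$. Let $\overline{\mathrm{Ad}}$ be its action on the quotient $\mathfrak l_u$ of $Z(u)$ by the solvable radical, with the quotient norm.
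6. A *bracket of length $j$* is any iterated Lie bracket of $j$ vectors. When $\rho$ is fixed, we often write $v$ for $\rho(v)$.

### 3.2. A quantitative higher rank condition

A *witness of size $B$* for $\rho$ consists of an abelian subalgebra $\mathfrak a\subset\mathfrak h$ and unit vectors $x,z_1,\dots,z_d\in\mathfrak a$ with the following properties.

**(W1)** For $v\in\{x,z_1,\dots,z_d\}$ and all $t$,
$$\|\mathrm{Ad}\exp tv\|\ge |t|/B,\qquad \|\mathrm{Ad}\exp tv_e\|\le B,\qquad |v_n|\le B .$$

**(W2)** The ball of radius $1/B$ in $\mathfrak g$ lies in the convex hull of the brackets of length at most $d$ of vectors from the unit balls of the spaces $\mathfrak s_i=\mathfrak s(z_i)$.

**(W3)** One of the following holds.

- *Type H.* We have $\chi(x)\ge1/B$. Each $z_i$ equals $x$, or has $\chi(z_i)=0$, or satisfies $\chi(tx+t'z_i)\ge(|t|+|t'|)/B$ for all $t,t'$.
- *Type P.* The function $\chi$ vanishes on $\mathfrak a$. There are a unit vector $y\in\mathfrak a$ and $g\in G$ with $\|\mathrm{Ad}\,g^{\pm1}\|\le B$ such that $\mathrm{Ad}(g)x_n$ is one of the representatives $u$, and
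$$\mathrm{Ad}(g)x_e\in\mathrm{Lie}(\mathcal K_u),\qquad \|\overline{\mathrm{Ad}}(g\exp(ty)g^{-1})\|\ge|t|/B\quad\text{for all }t.$$

**Lemma 3.1.** *There is a semialgebraic function $B\ge2$ on the set of higher rank actions such that each $\rho$ has a witness of size $B(\rho)$.*

*Proof.* We first choose the vectors. In case (H), take $x$ with $x_h\ne0$.

Suppose the hyperbolic parts of $\rho(\mathfrak a)$ span a space of dimension at least two. For each weight $\mu$ of this space on $\mathfrak g$, choose $z$ with $z_h\neq0$ and $\mu(z_h)=0$, taking $z=x$ if $\mu(x_h)=0$. The spaces $\mathfrak s(z)$ span $\mathfrak g$, and $z_h$ is independent of $x_h$ whenever $z\ne x$.

If the hyperbolic parts span a line, there is $z$ with $z_h=0\ne z_n$. The reductive algebra $Z(x_h)$ contains an $\mathfrak{sl}_2$-triple through $z_n$. This triple and the highest weight vectors $Z(z_n)$ generate $\mathfrak g$, so we use $x$ and $z$.

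In case (P), the definition supplies $x$, $y$ and the $z_i$. Since $x_e$ generates a relatively compact subgroup centralizing $x_n$, a suitable $g$ exists. The element $\mathrm{Ad}(g)y_n$ is nilpotent and lies outside $[u,\mathfrak g]$. Its image $\bar y$ in $\mathfrak l_u$ is therefore nonzero and nilpotent.

Now replace the conditions involving exponentials by the following ones.

- For $v=x,z_i$, and for $v=y$ in type P, there is $g'$ with $\mathrm{Ad}(g')v_e\in\mathfrak k$ and $\|\mathrm{Ad}\,g'^{\pm1}\|\le B$.
- For $v=x,z_i$, either $\chi(v)\ge1/B$, or $v_h=0$ and $\|e^{t\,\mathrm{ad}\,v_n}\|\ge|t|/B$ for all $t$.
- In type P, $\|e^{t\,\mathrm{ad}\,\bar y}\|\ge|t|/B$ for all $t$.

The modified conditions hold for large $B$, and they imply the original conditions with size $B^5$. They are semialgebraic, because $\mathrm{Ad}(G)$ and the Jordan decomposition are semialgebraic and nilpotent exponentials are polynomial. By the Tarski–Seidenberg theorem we may take $B(\rho)=(2+\inf B)^5$. ∎

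### 3.3. Choice of the base point

Let $\mathcal R_0\subset\mathcal R$ be a closed ball about $\rho_0$ on which the hypothesis of Theorem 1.2 holds. At points of $\mathcal R_0$ that do not have higher rank, define $B(\rho)\ge2$ semialgebraically so that
$$\mathrm{Ad}(g)\rho(v)\in\mathfrak k,\qquad \|\mathrm{Ad}\,g\|\,\|\mathrm{Ad}\,g^{-1}\|\le B(\rho)\tag{3.1}$$
for some unit vector $v$ and some $g\in G$. The function $B$ is finite everywhere on $\mathcal R_0$, but it need not be bounded.

**Lemma 3.2.** *There is an increasing function $\Lambda\geq1$ with the following property. For $K\ge1$, $M\ge2$ and $\bar\rho\in\mathcal R_0$, there are $N\in[M,M^{\Lambda(K)}]$ and $\rho\in\mathcal R_0$ such that*
$$B(\rho)\le N,\qquad |\rho-\bar\rho|\le N^{-K}.$$

*Proof.* We use standard facts from [BCR, Chapter 2]. A semialgebraic function on a compact semialgebraic set is continuous outside a closed semialgebraic subset of smaller dimension. So there are compact semialgebraic sets
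$$\mathcal R_0=\Sigma_0\supset\Sigma_1\supset\dots\supset\Sigma_m=\emptyset$$
such that the restriction of $B$ to $\Sigma_j\setminus\Sigma_{j+1}$ is continuous.

The supremum of $B$ on $\{\rho\in\Sigma_j:\mathrm{dist}(\rho,\Sigma_{j+1})\ge t\}$ is finite, monotone and semialgebraic in $t$. Hence it is at most $t^{-\gamma}$ for $0<t\le1/2$, for some $\gamma\ge1$ independent of $j$.

Put $M_m=M$ and $M_j=M_{j+1}^{\gamma(K+1)}$. Let $j$ be the largest index with $\mathrm{dist}(\bar\rho,\Sigma_j)\le M_j^{-K}$, and let $\rho\in\Sigma_j$ be nearest to $\bar\rho$. Then $j<m$ and
$$\mathrm{dist}(\rho,\Sigma_{j+1})\ge M_{j+1}^{-K}-M_j^{-K}\ge M_{j+1}^{-K-1}.$$
Thus $B(\rho)\le M_j$. Take $N=M_j$ and $\Lambda(K)=(\gamma(K+1))^m$. ∎

## 4. Preliminaries on unitary representation theory

### 4.1. Decay of matrix coefficients

The following is the standard consequence of the strong spectral gap for irreducible lattices; see [KM, §3] and [KeS].

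**Theorem 4.1.** *There are $\kappa\in(0,1)$ and an integer $s\ge1$ such that, for smooth $f,f'\in L_0^2$ and $g\in G$,*
$$|\langle\pi(g)f,f'\rangle|\le C\|\mathrm{Ad}\,g\|^{-\kappa}\|f\|_s\|f'\|_s .$$

We need a version on $Q_u$ that involves only $\mathcal K_u$. For $M\ge1$, let $P_M$ be the spectral projection in $L_0^2$ of a bi-invariant Laplacian of $\mathcal K_u$ onto $[0,M^2]$.

**Lemma 4.2.** *Suppose $\mathfrak l_u\neq0$. After decreasing $\kappa$, we have $\|P_M\pi(q)P_M\|\le CM^d\|\overline{\mathrm{Ad}}\,q\|^{-\kappa}$ for $q\in Q_u$.*

*Proof.* We use the majorization argument of [CHH]. By Theorem 4.1, a tensor power $(L_0^2)^{\otimes m}$ has a dense subspace of vectors with square integrable matrix coefficients. It therefore embeds in a multiple of $L^2(G)$ [Di, 13.8.6]. As a representation of $Q_u$, it embeds in a multiple of $L^2(Q_u)$.

Let $f$ be a unit vector in the range of $P_M$. Its $\mathcal K_u$-span has dimension at most $CM^d$. View $F=f^{\otimes m}$ as a vector-valued function on $Q_u$, and let $F_j$ be an orthonormal basis of its $\mathcal K_u$-span. The function $\Phi=(\sum|F_j|^2)^{1/2}$ is left $\mathcal K_u$-invariant, dominates $|F|$, and satisfies $\|\Phi\|^2\le(CM^d)^m$.

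Taking $L^2$ norms along the cosets of $\ker\overline{\mathrm{Ad}}$ gives a function $\bar\Phi$ on the adjoint group of $\mathfrak l_u$. It has the same norm and is invariant under a maximal compact subgroup. Construct $\bar\Phi'$ in the same way from a second unit vector $f'$. With $\bar q=\overline{\mathrm{Ad}}\,q$, the Cauchy–Schwarz inequality along cosets gives
$$|\langle\pi(q)f,f'\rangle|^m\le\langle\bar\Phi(\bar q^{-1}\cdot),\bar\Phi'\rangle\le\Xi(\bar q)\|\bar\Phi\|\|\bar\Phi'\|.$$
The last inequality is [CHH, Theorem 2] for invariant vectors in the regular representation. Harish-Chandra's function $\Xi(\bar q)$ is bounded by a constant times a negative power of $\|\bar q\|$. Take $m$-th roots. ∎

### 4.2. Averaging operators

For $v\in\mathfrak g$ and $\mathrm{Re}\,\lambda\le0$, put $D=v+\lambda$ and $e^{tD}=e^{t\lambda}\pi(\exp tv)$. Define
$$A_T=\frac1T\int_T^{2T}e^{tD}\,dt,\qquad I_T=-\frac1T\int_T^{2T}\!\!\int_0^te^{t'D}\,dt'\,dt .$$
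On $L^2$ we have
$$1=A_T+I_TD,\qquad\|A_T\|\le1,\qquad\|I_T\|\le2T.\tag{4.1}$$
If $\|\mathrm{Ad}\exp tv\|\ge|t|/N$ for all $t$, then
$$\|A_Tf\|_{-s}\le C(N/T)^{\kappa/2}\|f\|,\qquad f\in L_0^2.\tag{4.2}$$
Indeed, for smooth $\varphi$ of mean zero, Theorem 4.1 gives
$$\|A_T^*\varphi\|^2\le CT^{-2}\iint_{[T,2T]^2}(N/|t-t'|)^\kappa\,dt\,dt'\,\|\varphi\|_s^2\le C(N/T)^\kappa\|\varphi\|_s^2,$$
and (4.2) follows by duality.

## 5. Conjugacy problem and linearization

### 5.1. The linearized operators

We identify vector fields with $\mathfrak g$-valued functions, so that $[v,\zeta]=v\zeta+(\mathrm{ad}\,v)\zeta$ for $v\in\mathfrak g$. For $\rho\in\mathcal R$ put
$$\partial\zeta(v)=[\rho v,\zeta],\qquad \partial q(v,v')=[\rho v,q(v')]-[\rho v',q(v)]-q([v,v']).$$
Then $\partial\partial\zeta=0$, and $\partial$ commutes with taking the mean over $X$. The map $\rho+q$ is an action exactly when
$$\partial q(v,v')+[q(v),q(v')]=0.\tag{5.1}$$

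**Convention for Sections 5–8.** We fix a sequence of pairs $(\rho,N)$, where $\rho\in\mathcal R_0$ has higher rank, $B(\rho)\le N$ and $N\to\infty$. We also fix witnesses of size $N$. All objects below are sequences, with the index suppressed.

We write $F\preceq N^a$ if $F\le N^{a+o(1)}$, and call $F$ *negligible* if this holds for every $a\in\mathbb R$. The exponents that we choose will never depend on the sequence.

### 5.2. An adapted norm

For $z=z_i$ and $w\in\mathfrak s_i$, define
$$|w|_i=N\max_{j\ge0}\sup_tN^{2j}\,|\mathrm{Ad}(\exp tz_e)(\mathrm{ad}\,z_n)^jw| .$$
By (W1), $N|w|\le|w|_i\le N^{3d}|w|$. In this norm $\mathrm{Ad}\exp tz_e$ is an isometry and $\mathrm{ad}\,z_n$ has norm at most $N^{-2}$. Moreover, $z_h$ centralizes $\mathfrak s_i$, and so does $z_n$ when $z_h=0$. Hence
$$|\mathrm{Ad}(\exp tz_i)w|_i\le e^2|w|_i\quad\text{if }|t|\le2N^2\text{ or }\chi(z_i)=0.\tag{5.2}$$

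Let $\Omega$ be the union of the unit balls of the norms $|\cdot|_i$. Let $\mathbb B$ be the convex hull of all brackets of elements of $\Omega$, and put $\theta=3d^2+1$.

By (W2), the convex hull of the brackets of length at most $d$ contains the Euclidean ball of radius $N^{-\theta}$. A bracket of length $j$ has Euclidean norm at most $N^{-j}$. So $\mathbb B$ is already the convex hull of the brackets of length at most $\theta$. It is the unit ball of a norm satisfying
$$N|w|\le|w|_*\le N^\theta|w|,\qquad|[v,w]|_*\le|v|_*|w|_*.\tag{5.3}$$

For a smooth function with values in a fixed finite-dimensional space, put
$$\|f\|_{*,k}=\sup\{\|w_1\cdots w_jf\|:0\le j\le k,\ w_1,\dots,w_j\in\mathbb B\}.$$
Let $\mathcal A^a$ be the space of sequences with $\|f\|_{*,k}\preceq N^a$ for every $k$, and put $\mathcal A=\bigcup_a\mathcal A^a$. A linear or bilinear map belongs to $\mathcal A^a$ if its values on unit vectors do. Put $\beta=\theta(d+1)$.

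**Lemma 5.1.**

1. *If $f\in\mathcal A^a$, then $\|f\|_{C^k}\preceq N^{a+\theta(k+d)}$, and $vf\in\mathcal A^{a+\theta}$ for bounded $v\in\mathfrak g$. For vector fields, $[\mathcal A^a,\mathcal A^b]\subset\mathcal A^{a+b+\beta}$.*
2. *If $f\in\mathcal A$ and $\|f\|_{-j}\preceq N^a$ with $j\ge0$, then $f\in\mathcal A^{a+\theta j}$.*
3. *Let $f\in\mathcal A$ be $\mathbb C^m$-valued with mean zero, and let $L$ be a bounded sequence of $m\times m$ matrices. If $(x+L)f\in\mathcal A^a$, then $f\in\mathcal A^{a+m\sigma_0}$. Here $\sigma_0$ depends only on $G$ and $\Gamma$.*

*Proof.* Part (1) follows from (5.3), the Sobolev embedding and the Leibniz rule.

For (2), suppose $f\in\mathcal A^b$. Integration by parts gives $\|f\|_{*,k}^2\le\|f\|_{*,k-1}\|f\|_{*,k+1}$. Therefore
$$\|f\|_{*,k}\le\|f\|^{1-k/k'}\|f\|_{*,k'}^{k/k'}\qquad(k'>k).$$
Taking $k'$ arbitrarily large proves the case $j=0$. In general, $\|f\|^2\le\|f\|_{-j}\|f\|_j\preceq N^{a+b+\theta j}$. Thus $f\in\mathcal A^{(a+\theta j+b)/2}$, and we iterate.

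For (3), triangularize $L$ by a unitary matrix. This reduces the claim to a scalar operator $D=x+\lambda$. Changing sign if necessary, assume $\mathrm{Re}\,\lambda\le0$. If $f\in\mathcal A^b$, then (4.1) and (4.2) give
$$\|f\|_{-s}\preceq TN^a+(N/T)^{\kappa/2}N^b.$$
Take $T=N^t$ with $t=1+2(\theta s+1)/\kappa$, and put $\sigma_0=t+\theta s$. By (2), $f\in\mathcal A^{\max(a+\sigma_0,\,b-1)}$. Iterate. ∎

**Lemma 5.2.** *Let $\zeta\in\mathcal A^{-a}$ and $V\in\mathcal A^0$ be vector fields, with $a\ge\beta+1$. The time-one map $\phi$ of $\zeta$ satisfies*
$$\phi^*V-V-[\zeta,V]\in\mathcal A^{-2(a-\beta)}.$$

*Proof.* We have $\|\zeta\|_{C^1}\to0$. So the $C^k$ norms of the flow $\phi^t$, $|t|\le1$, are bounded by powers of $N$ depending only on $k$. Taylor's formula reads
$$\phi^*V=\sum_{j<J}\frac{(\mathrm{ad}\,\zeta)^jV}{j!}+\int_0^1\frac{(1-t)^{J-1}}{(J-1)!}(\phi^t)^*(\mathrm{ad}\,\zeta)^JV\,dt .$$
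By Lemma 5.1(1), $(\mathrm{ad}\,\zeta)^jV\in\mathcal A^{-j(a-\beta)}$. For any given $k$, the integral is smaller in $C^k$ than any prescribed power of $N$ once $J$ is large. ∎

## 6. Almost cocycle equation

Let $\lambda:\mathfrak a\to\mathbb C$ be a joint eigenvalue of $\mathrm{ad}\,\rho(\mathfrak a)$ on $\mathfrak g_{\mathbb C}$. Put $D_v=v+\lambda(v)$; these operators commute. Consider a linear map $\omega$ from $\mathfrak a$ to smooth complex functions of mean zero, such that for unit vectors $v,v'$,
$$\omega(v)\in\mathcal A^0,\qquad D_v\omega(v')-D_{v'}\omega(v)\in\mathcal A^{-b}.\tag{6.1}$$

**Proposition 6.1.** *For each $a>0$ there are $b,c>0$ with the following property. If (6.1) holds, there are $\eta_0\in L_0^2$ and smooth functions $\eta_1,\dots,\eta_d$ such that*
$$\|\omega(x)-D_x\eta_0\|_{-s}\preceq N^{-a}\tag{6.2}$$
*and, for all $1\le i\le d$ and $k\ge0$,*
$$\|\eta_0\|\preceq N^c,\qquad\|\eta_0-\eta_i\|_{-s}\preceq N^{-a},\qquad\sup_{|w|_i\le1}\|w^k\eta_i\|\preceq N^c.\tag{6.3}$$

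*Proof.* Changing signs of $x$ and the $z_i$, assume that $\mathrm{Re}\,\lambda\le0$ on each of them. Write $A_{v,T}$ and $I_{v,T}$ for the operators of Section 4.2 attached to $D_v$.

We will choose $c\ge2$, and afterwards $b$. Put $T_i=N^2$ if $\chi(z_i)>0$, and $T_i=N^c$ otherwise. Define
$$\eta_i=I_{z_i,T_i}\,\omega(z_i).$$
For $z=z_i$ we have $w^ke^{tD_z}=e^{tD_z}(\mathrm{Ad}(\exp(-tz))w)^k$. So (5.2) gives the last estimate in (6.3). Abbreviate $A_z=A_{z,T_i}$ and $I_z=I_{z,T_i}$. We treat the terms of the sequence according to the type of their witness.

**Type H.** Put $A_x=A_{x,N^2}$, $I_x=I_{x,N^2}$ and $\eta_0=I_x\omega(x)$. Then $\|\eta_0\|\preceq N^2$. By Theorem 4.1,
$$\|e^{tD_x+t'D_z}\omega(v)\|_{-s}\le Ce^{-\kappa\chi(tx+t'z)}\|\omega(v)\|_s\qquad(t,t'\ge0).\tag{6.4}$$
This is negligible whenever $\chi(tx+t'z)\ge N$. In particular, $\omega(x)-D_x\eta_0=A_x\omega(x)$ is negligible in $H^{-s}$, which proves (6.2).

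If $z_i=x$, then $\eta_i=\eta_0$. Otherwise (4.1) and (6.1) give
$$\eta_0-\eta_i=A_z\eta_0-I_zA_x\omega(z)+I_zI_x\big(D_z\omega(x)-D_x\omega(z)\big).$$
The last term has norm $\preceq N^{c+2-b}$. The middle term involves only times $t\ge N^2$ along $x$. It is negligible in $H^{-s}$ by (W3) and (6.4).

If $\chi(z)>0$, the first term is negligible for the same reason, with $x$ and $z$ interchanged. If $\chi(z)=0$, then (4.2) bounds its $H^{-s}$ norm by $N^{2+(1-c)\kappa/2+o(1)}$. Large $c$ and then large $b$ give (6.3).

**Type P.** Here $\lambda$ is purely imaginary. Put $P=\pi(g)^{-1}P_M\pi(g)$ with $M=N^{\theta+2}$. The projection $P$ commutes with $e^{tD_x}$, because $u$ is central in $Q_u$ and $\mathrm{Ad}(g)x_e\in\mathrm{Lie}(\mathcal K_u)$.

The Laplacian of $g^{-1}\mathcal K_ug$ is, up to sign, a sum of squares of vectors of $*$-norm $O(N^{\theta+1})$. Applying high powers of it shows that $\|(1-P)\omega(x)\|$ is negligible.

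Lemma 4.2 and (W3) give
$$\|A_{y,T}P\|^2\le T^{-2}\iint_{[T,2T]^2}\|P\pi(\exp(t-t')y)P\|\,dt\,dt'\le CM^d(N/T)^\kappa.$$
For a fixed large $c_0$ and $T=N^{c_0}$, this is eventually at most $1/4$. Write $A_y,I_y$ for the operators with this $T$, and define
$$\eta_0=(1-A_yP)^{-1}I_y\omega(y).$$
Then $\|\eta_0\|\preceq N^{c_0}$. All the operators in this formula commute with $e^{tD_x}$. We may therefore apply $D_x$ to $\omega(y)$, and replace the result by $D_y\omega(x)$ using (6.1). Since
$$I_yD_y=(1-A_yP)-A_y(1-P),$$
we obtain
$$\|D_x\eta_0-\omega(x)\|\preceq N^{c_0-b}.\tag{6.5}$$

By (4.2), we can choose $c\ge c_0$ so that $\|A_z\eta_0\|_{-s}\preceq N^{-a}$. Put $f=(1-A_z)\eta_0-\eta_i$. Then $\|f\|\preceq N^c$. In
$$D_xf=(1-A_z)D_x\eta_0-I_zD_x\omega(z)$$
the main terms cancel, by (6.5), (6.1) and (4.1). Hence $\|D_xf\|\preceq N^{c-b}$. Apply (4.1) and (4.2) along $x$, with a time $T'$, to get
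$$\|f\|_{-s}\preceq T'N^{c-b}+(N/T')^{\kappa/2}N^c.$$
Choose $T'$ to be a large power of $N$, and then take $b$ large. This proves (6.2) and (6.3). ∎

## 7. Smoothing along a generating set

We now combine the separate decompositions in (6.3) into one approximation that is regular in all directions.

**Proposition 7.1.** *If $\eta_0\in L_0^2$ and the $\eta_i$ satisfy (6.3), then there is $\eta\in\mathcal A^c$ of mean zero with $\|\eta-\eta_0\|_{-s}\preceq N^{-a}$.*

Fix $\tau\in(0,1)$ and put $r=N^{-2\tau\theta}$. Constants in this section may depend on $\tau,a,c$. We start with a uniform form of the commutator argument of [Hö, NSW].

**Lemma 7.2.** *If $|v|_*\le r$ and $N$ is large, then*
$$\exp v=\exp(t_1w_1)\cdots\exp(t_mw_m)\exp v',$$
*where $m$ is bounded, $w_j\in\Omega$, $|t_j|\le N^{-2\tau}$ and $|v'|_*\le N^{-a-c}$.*

*Proof.* Suppose $|v|_*\le r'\le r$. By Carathéodory's theorem, $v$ is a sum of at most $d+1$ terms $\gamma V$. Here $0\le\gamma\le r'$, and $V$ is a bracket of some length $j\le\theta$ of elements $w\in\Omega$.

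The corresponding iterated group commutator of the elements $\exp(\gamma^{1/j}w)$ equals $\exp(\gamma V+O(r'^{1+1/\theta}))$. This follows from the Campbell–Hausdorff formula, whose estimates in $|\cdot|_*$ are uniform by (5.3).

Multiplying these commutators represents $\exp v$ up to a right factor $\exp v''$ with $|v''|_*\le Cr'^{1+1/\theta}$. Repeat with $v''$. A bounded number of repetitions suffices. ∎

*Proof of Proposition 7.1.* For a finite signed measure $\mu$ on $G$, write $\pi(\mu)=\int\pi(g)\,d\mu(g)$, and let $\|\mu\|$ be its total variation. If $\mu$ is carried by $\exp\mathbb B$, then $\pi(\mu)$ has norm at most $C\|\mu\|$ on $H^{-s}$. For the norm $\|\cdot\|_{*,k}$ its operator norm is at most $e^k\|\mu\|$.

**Step 1: one direction.** Choose $k$ with $k\tau\ge a+c$. Choose $\psi\in C_c^\infty(-1,1)$ with integral one and with vanishing moments of orders $1,\dots,k-1$. For $w\in\Omega$ put
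$$S_w=\int\psi(t)\,\pi(\exp(tN^{-\tau}w))\,dt .$$
If $|w|_i\le1$, Taylor's formula gives $\|(1-S_w)\eta_i\|\le CN^{-k\tau}\|w^k\eta_i\|$. By (6.3), therefore,
$$\sup_{w\in\Omega}\|(1-S_w)\eta_0\|_{-s}\preceq N^{-a}.\tag{7.1}$$
For $|t|\le N^{-2\tau}$, the operator $(1-\pi(\exp tw))S_w$ is given by a measure of total variation at most $|t|N^\tau\|\psi'\|_{L^1}\le CN^{-\tau}$. That measure is supported on $\{\exp t'w:|t'|\le2N^{-\tau}\}$.

**Step 2: a small ball.** Let $|v|_*\le r$. Apply Lemma 7.2, and let $g_j$ be the product of the first $j$ factors. Then
$$(1-\pi(\exp v))\eta_0=\sum_{j=1}^m\pi(g_{j-1})(1-\pi(\exp t_jw_j))\eta_0+\pi(g_m)(1-\pi(\exp v'))\eta_0 .$$
The last term has $H^{-s}$ norm at most $C|v'|\|\eta_0\|\preceq N^{-a}$. In the $j$-th summand, replace $\eta_0$ by $S_{w_j}\eta_0$, using (7.1). For large $N$ this gives
$$(1-\pi(\exp v))\eta_0=\pi(\mu)\eta_0+f,\tag{7.2}$$
where $\mu$ is carried by $\exp\mathbb B$, $\|\mu\|\le CN^{-\tau}$ and $\|f\|_{-s}\le\delta$. The bound $\delta\preceq N^{-a}$ does not depend on $v$.

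The set of all right-hand sides in (7.2) is convex and weakly compact in $H^{-s}$. So averages over $v$ have a representation of the same form.

**Step 3: a smoothing operator.** Choose an Auerbach basis $Y_1,\dots,Y_d$ for $|\cdot|_*$, so that the vectors and their dual functionals have norm one. Fix a smooth probability density $\varphi$ supported in $\{\sum|t_j|<1\}$. Put
$$S=\int\varphi(t)\,\pi(\exp v(t))\,dt,\qquad v(t)=r\sum t_jY_j .$$
In exponential coordinates, differentiation on the left by $w\in\mathbb B$ is the vector field $\frac{\mathrm{ad}\,v}{e^{\mathrm{ad}\,v}-1}w$. In the variables $t$, this is $r^{-1}$ times a vector field whose derivatives of each order are uniformly bounded, by (5.3). Integration by parts gives
$$\|Sf\|_{*,k}\le C_kr^{-k}\|f\|\qquad(k\ge0).$$

**Step 4: a Neumann series.** Averaging (7.2) gives $\eta_0=S\eta_0+R\eta_0+f$, with $R=\pi(\mu)$ and $f$ as in Step 2. Fix $J$ with $J\tau\ge a+c$, and put
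$$\eta^\tau=\sum_{j<J}R^jS\eta_0 .$$
Then $\eta_0-\eta^\tau=R^J\eta_0+\sum_{j<J}R^jf$. Consequently,
$$\|\eta^\tau-\eta_0\|_{-s}\preceq N^{-a},\qquad\|\eta^\tau\|_{*,k}\preceq N^{c+2\tau\theta k}\quad(k\ge0).$$

Finally, for each $j\geq2$ these estimates hold for $\tau=1/j$ and all $k\le j$, from some point of the sequence on, with the $o(1)$ terms at most $1/j$. Letting $j$ tend to infinity slowly enough along the sequence produces $\eta$. All the operators used preserve mean zero. ∎

## 8. Construction of global splittings

**Theorem 8.1.** *There are $b,\sigma>0$, depending only on $G$, $\Gamma$ and $\dim\mathfrak h$, with the following property. Let $q:\mathfrak h\to\mathrm{Vect}^\infty(X)$ be linear with mean zero, and suppose $q\in\mathcal A^0$ and $\partial q\in\mathcal A^{-b}$. Then there is a vector field $\zeta\in\mathcal A^\sigma$ of mean zero such that $q-\partial\zeta\in\mathcal A^{-1}$.*

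*Proof.* **Step 1: the scalar equation.** We claim that for each $a>0$, if $b$ is large enough, (6.1) implies the existence of $\eta\in\mathcal A^{\sigma_0}$ of mean zero with
$$\omega(v)-D_v\eta\in\mathcal A^{-a}\quad\text{for unit }v\in\mathfrak a.$$

Apply Propositions 6.1 and 7.1 with a large exponent $a'$. They give $\eta\in\mathcal A$ with $\|\omega(x)-D_x\eta\|_{-s-1}\preceq N^{-a'}$. By Lemma 5.1(2), $\omega(x)-D_x\eta\in\mathcal A^{-a'+\theta(s+1)}$. By (6.1),
$$D_x(\omega(v)-D_v\eta)\in D_v(\omega(x)-D_x\eta)+\mathcal A^{-b}.$$
Lemma 5.1(3) gives the required error bound when $a'$ and $b$ are large. Since $D_x\eta\in\mathcal A^0$, the same lemma gives $\eta\in\mathcal A^{\sigma_0}$.

**Step 2: the adjoint representation of $\mathfrak a$.** Choose an orthonormal basis $V_1,\dots,V_d$ of $\mathfrak g_{\mathbb C}$ for which each $F_j=\mathrm{span}(V_1,\dots,V_j)$ is $\mathfrak a$-invariant. In this step all cochains are restricted to $\mathfrak a$ and have mean zero. We prove the following by induction on $j$.

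> For each $a>0$ there is $b$ such that, if $q\in\mathcal A^0$ is $F_j$-valued and $\partial q\in\mathcal A^{-b}$, then $q-\partial\zeta\in\mathcal A^{-a}$ for some $\zeta\in\mathcal A$.

The case $j=0$ is trivial. In general, the $j$-th coordinate of $q$ satisfies (6.1) for a joint eigenvalue $\lambda$. Solve it by Step 1 with error in $\mathcal A^{-a'}$, obtaining $\eta\in\mathcal A^{\sigma_0}$.

Let $q'$ be $q-\partial(\eta V_j)$ with its $j$-th coordinate deleted. Then $q'$ is $F_{j-1}$-valued, and
$$q'\in\mathcal A^{\sigma_0+\theta},\qquad\partial q'\in\mathcal A^{\max(-b,\,-a'+\theta)}.$$
Apply the induction hypothesis to $N^{-\sigma_0-\theta}q'$, with exponent $a+\sigma_0+\theta$. This is allowed for large $a'$ and $b$, because $\sigma_0$ does not depend on $a'$. The induction is complete. For $j=d$ we take real parts.

**Step 3: from $\mathfrak a$ to $\mathfrak h$.** Put $q'=q-\partial\zeta$, now on all of $\mathfrak h$. Then $q'\in\mathcal A$, $q'(x)\in\mathcal A^{-a}$ and $\partial q'=\partial q$. For $v\in\mathfrak h$,
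$$[\rho x,q'(v)]-q'([x,v])=\partial q(x,v)+[\rho v,q'(x)].$$
Regard $q'$ as a function with values in $\mathrm{Hom}(\mathfrak h,\mathfrak g)$. The left side has the form $(x+L)q'$ with $L$ bounded. The right side lies in $\mathcal A^{\max(-b,\,-a+\theta)}$.

For large $a$ and $b$, Lemma 5.1(3) gives $q'\in\mathcal A^{-1}$. Applied to $[\rho x,\zeta]\in\mathcal A^0$, it also gives $\zeta\in\mathcal A^{d\sigma_0}$. ∎

## 9. Proof of Theorem 1.2

### 9.1. Iterative step and the error estimate

For $\xi:X\to\mathfrak g$ put $h_\xi(p)=\exp(\xi(p))p$. We use the standard tame estimates for flows, compositions and inverses of maps $C^1$ close to the identity. We also use smoothing operators $\mathsf S_M$ satisfying
$$\|\mathsf S_M\xi\|_{C^k}\le C_kM^k\|\xi\|_{C^0},\qquad\|\xi-\mathsf S_M\xi\|_{C^1}\le C_kM^{-k}\|\xi\|_{C^{k+1}};$$
see [Ha]. Fix
$$K_0=b+4(\sigma+\beta+d+1),$$
with $b,\sigma$ from Theorem 8.1.

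**Proposition 9.1.** *For $L\ge K\ge K_0$ there is $\ell=\ell(K,L)$ with the following property. Let $N\ge\ell$, let $\rho\in\mathcal R_0$ have higher rank with $B(\rho)\le N$, and let $E$ be an action such that*
$$\|E-\rho\|_{C^0}\le2N^{-K},\qquad\|E\|_{C^k}\le N^k\quad(1\le k\le\ell).$$
*Then there are a diffeomorphism $h_\xi$ and $\rho'\in\mathcal R$ such that*
$$\|h_\xi^*E-\rho'\|_{C^0}\le N^{-L},\qquad|\rho'-\rho|\le N^{-K/2},\tag{9.1}$$
$$\|\xi\|_{C^k}\le C_kN^{(\theta+1)k-K/2}\qquad\text{for all }k\ge0.\tag{9.2}$$

The error exponent $L$ is arbitrary, while the frequency exponent $\theta+1$ is fixed.

*Proof.* Otherwise there is a sequence of counterexamples with $\ell\to\infty$, and hence $N\to\infty$. We apply Sections 5–8 to this sequence. Vectors in $\mathbb B$ have Euclidean norm at most $1/N$, so $E-\rho\in\mathcal A^0$. By Lemma 5.1(2), $E-\rho\in\mathcal A^{-K}$.

Starting with $E_0=E$, we construct conjugate actions
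$$E_j=\rho+c_j+q_j,\qquad c_j\in\mathcal A^{-K},\quad q_j\in\mathcal A^{-K-j},$$
where $c_j$ is constant on $X$ and $q_j$ has mean zero.

The mean zero part of (5.1) shows that $\partial q_j\in\mathcal A^{-2K-j+\beta}$. Since $K\ge b+\beta$, Theorem 8.1 applies to $N^{K+j}q_j$. It gives
$$\zeta_j\in\mathcal A^{-K-j+\sigma},\qquad q_j-\partial\zeta_j\in\mathcal A^{-K-j-1}.$$
Let $\phi_j$ be the time-one map of $\zeta_j$, and put $E_{j+1}=\phi_j^*E_j$. By Lemma 5.2,
$$E_{j+1}\in\rho+c_j+(q_j-\partial\zeta_j)+[\zeta_j,c_j+q_j]+\mathcal A^{-2(K+j-\sigma-\beta)}.$$
As $K\ge2\sigma+2\beta+1$, all terms after $\rho+c_j$ lie in $\mathcal A^{-K-j-1}$. This completes the induction.

For any fixed $J$ we have $\|q_J\|_{C^1}\preceq N^{-K-J+\beta}$. Hence $\rho+c_J$ satisfies the polynomial equations defining $\mathcal R$ up to an error of this size. By the Łojasiewicz inequality [BCR, §2.6], on a bounded set the distance to $\mathcal R$ is at most a constant times a fixed positive power of that error. So for $J$ large there is $\rho'\in\mathcal R$ with
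$$\|E_J-\rho'\|_{C^0}\preceq N^{-L-1},\qquad|\rho'-\rho|\preceq N^{-K}.$$

Write $\phi_0\circ\dots\circ\phi_{J-1}=h_{\xi_0}$ with $\xi_0$ small. The tame estimates and Lemma 5.1(1) give
$$\|\xi_0\|_{C^k}\preceq N^{-K+\sigma+\theta(k+d)}.$$
In particular, $\|\xi_0\|_{C^0}\le N^{-K/2}$ eventually. Put $\xi=\mathsf S_{N^{\theta+1}}\xi_0$. Then (9.2) holds, and $\|\xi-\xi_0\|_{C^1}$ is negligible.

Since $\|E\|_{C^1}\le N$, the norm $\|h_\xi^*E-E_J\|_{C^0}$ is also negligible. Thus (9.1) eventually holds, which is a contradiction. ∎

### 9.2. Setting up the iterative process

For $E'=h_\xi^*E$, the tame estimates and (9.2) give, for every $k\ge1$,
$$\|E'\|_{C^k}\le C_k'\big(\|E\|_{C^k}+\|\xi\|_{C^{k+1}}\|E\|_{C^1}\big)\le C_k''\big(\|E\|_{C^k}+N^{(\theta+1)k}\big).\tag{9.3}$$
These constants do not depend on $K$ or $L$. Put
$$L_K=(\theta+2)(K+1)\Lambda(K+1),\qquad\ell_K=\ell(K,L_K),\qquad\nu_k(E,M)=M^{-k}\|E\|_{C^k}.$$
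Call a pair $(E,M)$ *admissible at level $K$* if

- $M\ge\max(2,\ell_K,2C_1'',\dots,2C_{\ell_K}'')$;
- $\mathrm{dist}_{C^0}(E,\mathcal R_0)\le M^{-K\Lambda(K)}$;
- $\nu_k(E,M)\le1$ for $1\le k\le\ell_K$.

Given such a pair, apply Lemma 3.2 to a point of $\mathcal R_0$ nearest to $E$. We get $N\in[M,M^{\Lambda(K)}]$ and $\rho\in\mathcal R_0$ with
$$B(\rho)\le N,\qquad\|E-\rho\|_{C^0}\le2N^{-K}.\tag{9.4}$$
If $\rho$ does not have higher rank, stop. Otherwise apply Proposition 9.1 with $L=L_K$, and put $E'=h_\xi^*E$ and $M'=N^{\theta+2}$. Then
$$\|E'-\rho'\|_{C^0}\le M'^{-(K+1)\Lambda(K+1)},\qquad\|E'-E\|_{C^0}\le4N^{-K/2}.\tag{9.5}$$
Moreover, (9.3) gives
$$\nu_k(E',M')\le\frac{C_k''}{M}\big(\nu_k(E,M)+1\big)\qquad\text{for every }k\ge1.\tag{9.6}$$

Provided $\rho'\in\mathcal R_0$, the pair $(E',M')$ is again admissible at level $K$. We raise the level to $K+1$ whenever the new pair is admissible at that level.

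### 9.3. Convergence

Put $\ell=\ell_{K_0}$ and fix a large $M_0$. If $E$ is sufficiently $C^\ell$ close to $\rho_0$, then $(E,M_0)$ is admissible at level $K_0$.

The scales grow at least by squaring. By (9.5), the total $C^0$ displacement of the actions is $O(1/M_0)$. For large $M_0$, every $\rho'$ therefore stays in $\mathcal R_0$.

Suppose the process never stops, as is always the case under hypothesis (1). Index its steps by $j$. By (9.6), each $\nu_k$ tends to zero. Together with (9.5), this shows that no level is kept forever, so $K_j\to\infty$. Now (9.2) gives
$$\sum_j\|\xi_j\|_{C^k}<\infty\quad\text{for all }k,\qquad\sum_j\|\xi_j\|_{C^1}=O(1/M_0).$$
Hence $h_{\xi_0}\circ\dots\circ h_{\xi_j}$ converges in $C^\infty$ to a diffeomorphism $h$, at $C^1$ distance $O(1/M_0)$ from the identity. By (9.5), $h^*E\in\mathcal R$, and $h^*E$ is within $O(1/M_0)$ of $\rho_0$.

Suppose instead that the process stops at an action $E_j$. Take $v,g$ from (3.1) for the base point $\rho$. The norm $|\mathrm{Ad}(g)\,\cdot\,|$ defines a metric on $X$ in which the flow of $\rho(v)$ is isometric. By (9.4), the time-$t$ maps of $E_j(v)$ and $\rho(v)$ are at distance at most $CtN^{-K}\|\mathrm{Ad}\,g\|$ in this metric.

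The pigeonhole principle in $\mathcal K$ gives an integer $1\le t\le CN^{2d}$ such that $\exp(t\rho(v))$ moves points by at most $N^{-2}$ in the same metric. Return to the standard metric using (3.1). As $K\ge2d+2$, the time-$t$ map of $E_j(v)$ moves points by $O(1/N)$.

The conjugacy constructed so far is $C^1$ close to the identity. So $tv$ is an $\varepsilon$-period of $E$ if $M_0$ is large. This proves Theorem 1.2. ∎

## 10. Proof of Theorems 1.3 and 1.4

### 10.1. Proof of Theorem 1.3

Injectivity on a subspace is an open condition. It therefore suffices to show that every abelian $\mathfrak b\subset\mathfrak g$ with $\dim\mathfrak b>m(G)$ has higher rank.

Let $\mathcal O$ be an adjoint orbit of dimension $2m(G)$. For $\xi\in\mathcal O$, the subspace $[\mathfrak b,\xi]\subset T_\xi\mathcal O$ is isotropic for the Kirillov–Kostant symplectic form, because $\mathfrak b$ is abelian. Its dimension is at most $m(G)$. Thus every $\xi\in\mathcal O$ commutes with some nonzero $v\in\mathfrak b$.

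Let $W$ be the sum of the centralizers of the nonzero nilpotent elements of $\mathfrak b$. If the element $v$ above is nilpotent, then $\xi\in W$. Otherwise $\xi\in Z(v_e+v_h)$, with $v_e+v_h\neq0$.

The semisimple parts of the elements of $\mathfrak b$ are simultaneously diagonalizable over $\mathbb C$. So only finitely many subspaces $Z(v_e+v_h)$ occur, and all are proper. The connected analytic manifold $\mathcal O$ spans $\mathfrak g$, and hence is not covered by finitely many proper subspaces. It follows that $W=\mathfrak g$.

Choose a nonzero nilpotent $y\in\mathfrak b$. For some nonzero nilpotent $x\in\mathfrak b$, the element $y$ is not Killing-orthogonal to $Z(x)$. Since $Z(x)^\perp=[x,\mathfrak g]$, this says $y\notin[x,\mathfrak g]$. As $x\in[x,\mathfrak g]$, the vectors $x,y$ are independent, so the split rank is at least two. Thus $\mathfrak b$ satisfies (H) if it is partially hyperbolic, and (P) otherwise. ∎

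### 10.2. Proof of Theorem 1.4

Partial hyperbolicity is an open condition, and it forces positive split rank. If $\rho_0$ is not a limit of actions of split rank one, then all nearby algebraic actions satisfy (H), and Theorem 1.2 applies. The converse follows from the next lemma.

**Lemma 10.1.** *A partially hyperbolic algebraic $\mathbb R^k$ action $\rho$ of split rank one has arbitrarily $C^\infty$ small perturbations that are not smoothly conjugate to any algebraic action.*

*Proof.* Write $\mathbb R^k=\mathfrak e\oplus\mathbb Rv$, where $\rho(\mathfrak e)$ is elliptic. Then $\chi=\chi(v)>0$. Let $\mathbb T$ be the compact closure of $\exp\rho(\mathfrak e)$, and let $\Phi^t$ be the flow of $v$.

We first construct a non-dense orbit by the usual nested ball argument. Let $\mathfrak u$ be a minimal nonzero $\mathrm{ad}\,v$-invariant subspace of the most expanded eigenspace of $\mathrm{ad}\,v_h$. It is abelian, and in a suitable Euclidean norm $\Phi^t$ acts on it by similarities of ratio $e^{t\chi}$.

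Fix $p_0\in X$. By compactness there is $\delta\in(0,1)$ with the following property. For every $p\in X$, the closed unit ball of $\mathfrak u$ contains a closed ball of radius $\delta$ on which $\mathrm{dist}(\exp(w)p,p_0)\ge\delta$.

Choose $t_0$ with $e^{t_0\chi}\delta=1$. The map $\Phi^{t_0}$ takes each such small ball to a unit ball in an $\exp\mathfrak u$-orbit. Nested balls now give a forward $\Phi^{t_0}$-orbit that avoids a neighborhood of $p_0$. So $\Phi^{t_0}$ has an invariant probability measure other than Haar measure.

Average this measure over $\mathbb T$ and over $\Phi^t$, $0\le t\le t_0$. The resulting invariant measure $\mu$ is still not Haar measure, because Haar measure is ergodic for $\Phi^{t_0}$. Hence there is a smooth $\mathbb T$-invariant function $f$ of Haar mean zero with $\int f\,d\mu\ne0$.

Keep $\rho$ on $\mathfrak e$, and replace $v$ by $(1+\epsilon f)^{-1}v$. This defines an action. At a point where the Birkhoff average $\bar f$ of $f$ under $\Phi^t$ exists, the top Lyapunov exponent of the new flow, transverse to its orbit, is $\chi/(1+\epsilon\bar f)$.

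By Birkhoff's theorem, $\bar f$ vanishes at some points and not at others. For an algebraic flow this exponent is the same at every point. So the new action is not conjugate to an algebraic one. ∎

## 11. Proof of the corollaries

### 11.1. Proof of Corollary 1.5

An orbit of rank one nilpotent matrices has dimension $2n-2$. So the first statement follows from Theorem 1.3.

By the Schur–Jacobson theorem [J], for $n\ge4$ the abelian subalgebras of maximal dimension are
$$\{v:\mathrm{im}\,v\subset W\subset\ker v\},\qquad\dim W\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}.$$
Their dimension is $\lfloor n^2/4\rfloor\ge n$. They form at most two conjugacy classes, each compact. Hence every nearby algebraic action has the form $\mathrm{Ad}(g)\circ\rho_0\circ\iota$, with $\iota$ a linear automorphism. Strong local rigidity follows. ∎

### 11.2. Proof of Corollary 1.6

The image $\mathfrak b$ of a nearby algebraic action has dimension $n-1$ and contains a regular matrix $J$. Thus $\mathfrak b=\mathbb R[J]\cap\mathfrak g$. Its elliptic subspace has dimension at most $\lfloor n/2\rfloor$, so its split rank is at least two. If $\mathfrak b$ is partially hyperbolic, (H) holds.

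Otherwise $\mathbb R[J]$ has no nontrivial idempotent. Then it is $\mathbb F[y]$ acting on $\mathbb F^m$, where $\mathbb F=\mathbb R$ or $\mathbb C$ and $y=\sum E_{i,i+1}$ is a nilpotent Jordan block. Our assumption on $n$ gives $m\ge4$.

Put $x=y^{m-1}$. Elements of $[x,\mathfrak g]$ map $\ker x$ into $\mathrm{im}\,x$, and $y$ does not. So $y\notin[x,\mathfrak g]$.

It remains to check generation. Write real matrices as $m\times m$ arrays of blocks in $\mathrm{End}_{\mathbb R}(\mathbb F)$. The centralizer $Z(x)$ contains all off-diagonal blocks $(i,j)$ with $i<m$ and $j>1$. It also contains a traceless matrix $\mathrm{diag}(a,b,\dots,b,a)$ with real $a\ne b$.

The centralizer of $y^{m-2}$ contains $E_{21}+E_{m,m-1}$. Its bracket with the diagonal matrix is $(b-a)(E_{21}-E_{m,m-1})$. So the generated algebra contains both $E_{21}$ and $E_{m,m-1}$. Further brackets give all off-diagonal blocks, and these generate $\mathfrak g$. Thus (P) holds. ∎

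### 11.3. Proof of Corollary 1.7

Being self-centralizing is an open condition on abelian subalgebras of a given dimension. A self-centralizing $\mathfrak b$ contains its projections $\mathfrak b_i$ to the simple ideals $\mathfrak g_i$. Each $\mathfrak b_i$ is self-centralizing in $\mathfrak g_i$, and in particular nonzero.

Suppose two of the $\mathfrak b_i$ contain non-elliptic elements $x$ and $y$. Then the split rank is at least two, so (H) holds if $\mathfrak b$ is partially hyperbolic. Otherwise (P) holds, since $Z(x_n)+Z(y_n)=\mathfrak g$ and $y_n\notin[x_n,\mathfrak g]$.

In the remaining case, all but at most one of the $\mathfrak b_i$ are elliptic, and are therefore compact Cartan subalgebras. Then $\mathfrak b$ has an elliptic direction. This case cannot occur if two factors have no compact Cartan subgroup. Both statements now follow from Theorem 1.2. ∎
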